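# Noise sensitivity of random walks beyond virtually abelian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brieussel and Tanaka proved that an aperiodic random walk with finite second moment on a virtually abelian group is noise sensitive in total variation if and only if the group has no homomorphism onto $\mathbb Z$. We extend this theorem to all virtually nilpotent groups, and we also treat periodic walks. Under a fourth moment assumption, we extend it to every walk with entropy $O(\sqrt n)$, on any finitely generated group. This covers virtually polycyclic groups and proves the conjecture of Benjamini and Brieussel that the first Grigorchuk group is noise sensitive. We also construct a Liouville simple random walk on a torsion group that is not noise sensitive, which answers a question of the same authors in the negative.

## 1. Introduction

Let $\Gamma$ be a group with a finite symmetric generating set $T\not\ni e$ and word length $|\cdot|$. Throughout, $\mu$ is a probability measure whose support generates $\Gamma$ as a semigroup. Let $w_n=\gamma_1\cdots\gamma_n$ be the $\mu$-random walk, $\mu_n$ its law, and $H_n=H(\mu_n)$ its entropy.

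Resample each increment independently with probability $\rho$ to obtain $w_n^\rho=\gamma_1^\rho\cdots\gamma_n^\rho$. Let $\pi_n^\rho$ be the law of $(w_n,w_n^\rho)$, and put
$$d_n(\rho)=\|\pi_n^\rho-\mu_n\otimes\mu_n\|_{\rm TV},\qquad \kappa_n(\rho)=\sup_{|f|,|f'|\le1}\operatorname{Cov}\big(f(w_n),f'(w_n^\rho)\big)\le 2d_n(\rho).$$
The walk is *noise sensitive* if $d_n(\rho)\to0$ for every $\rho\in(0,1]$. It is *Liouville* if all bounded harmonic functions are constant. When $H_1<\infty$, this is equivalent to $H_n=o(n)$ [KV].

Let $q=\gcd\{n:\mu_n(e)>0\}$ be the period. Sending $\operatorname{supp}\mu_n$ to $n \bmod q$ defines a homomorphism $\Gamma\to\mathbb Z/q$. We denote its kernel by $\Gamma_0$. The measure $\mu_q$ is aperiodic and generates $\Gamma_0$ as a semigroup. For aperiodic walks, $\Gamma_0=\Gamma$.

### Previous results

Benjamini and Brieussel [BB] showed that a homomorphism onto $\mathbb Z$ obstructs noise sensitivity, and that so does failure of the Liouville property. They proved that on the infinite dihedral group $D_\infty$ the lazy simple random walk is noise sensitive, while the simple random walk is not. Tanaka [T] treated affine Weyl groups.

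The best positive result I know is that of Brieussel and Tanaka [BT]: *an aperiodic walk with finite second moment on a virtually abelian group is noise sensitive if and only if the group has no homomorphism onto $\mathbb Z$.* To my knowledge, no noise sensitive walk was known on a group that is not virtually abelian.

On the negative side, Bénard and Tanaka [BeT] proved that $d_n(\rho)\to1$ for all $\rho<1$ for symmetric walks with an exponential moment on non-elementary hyperbolic groups that map onto $\mathbb Z$.

For finitely supported measures, [BB] posed the following problems.

- Question 1.5: is a Liouville walk noise sensitive if no finite index subgroup maps onto $\mathbb Z$?
- Conjecture 1.6: the first Grigorchuk group is noise sensitive.
- Conjecture 1.7: $H(w_n^\rho\mid w_n)/H_n\to1$ for all $\rho\in(0,1)$ if and only if the walk is Liouville.
- Is the wreath product of a finite group with $D_\infty$ noise sensitive for some measure?

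### New results

**Theorem A.** *Suppose that either*

*(a) $\Gamma$ is virtually nilpotent and $\mu$ has finite second moment, or*

*(b) $\mu$ has finite fourth moment and $H_n=O(\sqrt n)$.*

*Then the walk is noise sensitive if and only if $\Gamma_0$ has no homomorphism onto $\mathbb Z$.*

Case (a) contains the theorem of [BT]. Case (b) has the following consequences.

**Corollary B.**

1. *Let $\Gamma$ be linear over a global field (for example, virtually polycyclic), and let $\mu$ have finite fourth moment. The walk is noise sensitive if and only if $\Gamma$ is virtually solvable and $\Gamma_0$ has no homomorphism onto $\mathbb Z$.*
2. *For a finite group $L$, every aperiodic walk with finite fourth moment on $L\wr D_\infty$ is noise sensitive.*
3. *Every symmetric finitely supported walk on the first Grigorchuk group is noise sensitive.*

The next theorem holds on all finitely generated groups. We write $I(\cdot\,;\cdot)$ for mutual information.

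**Theorem C.** *Let $\mu$ be finitely supported and aperiodic.*

1. *If $\Gamma$ has no homomorphism onto $\mathbb Z$, there is $C=C(\Gamma,\mu)$ such that for all $n\ge1$ and $\rho\in(0,1]$,*
$$d_n(\rho)+I(\gamma_1,\dots,\gamma_n;\,w_n^\rho)\le C\,\frac{H_n^2}{\rho n}.$$
2. *We have $\kappa_n(\rho)\to0$ for all $\rho\in(0,1]$ if and only if the walk is Liouville and $\Gamma$ has no homomorphism onto $\mathbb Z$.*

On virtually nilpotent groups, part 1 gives the rate $(\log n)^2/(\rho n)$. For Liouville walks it gives $I(w_n;w_n^\rho)=o(H_n)$. Together with the converse in [BB, Theorem 1.2], this proves Conjecture 1.7 for aperiodic walks on groups with no homomorphism onto $\mathbb Z$.

Part 2 says that, for $\kappa_n$, the two known obstructions are the only ones. For total variation this is false.

**Theorem D.** *There is a finitely generated torsion group with an aperiodic Liouville simple random walk such that $\limsup_n d_n(\rho)=1$ for every $\rho<1$.*

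Thus Question 1.5 has a negative answer, and $O(\sqrt n)$ cannot be replaced by $o(n)$ in Theorem A. I do not know whether the exponent $1/2$ or the fourth moment in (b) is optimal.

The proofs use no local limit theorem. The main point is Lemma 3.1: without homomorphisms onto $\mathbb Z$, inserting an element in the middle of a product has only a second order effect.

## 2. Preliminaries

Convolution is written by juxtaposition, and $\lambda(f)=\sum_x\lambda(x)f(x)$. Constants $c,C>0$ may change from line to line.

The Hellinger distance between probability measures is $h(\alpha,\beta)=\|\sqrt\alpha-\sqrt\beta\|_2$. Its square is jointly convex and at most $2$, and
$$\|\alpha-\beta\|_1\le2h,\qquad \sum\frac{(\alpha-\beta)^2}{\alpha+\beta}\le2h^2,\qquad h^2\le {\rm KL}(\alpha\|\beta)\le\sum\frac{(\alpha-\beta)^2}{\beta}.\tag{2.1}$$

A square integrable function $Y$ of $\gamma=(\gamma_1,\dots,\gamma_n)$ has an orthogonal Efron–Stein decomposition $Y=\sum_{S\subset\{1,\dots,n\}}Y_S$; see [O, Ch. 8]. Averaging over the coordinates in a set $J$ deletes the terms with $S\cap J\ne\emptyset$, and
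$$\mathbb E[Y(\gamma^\rho)\mid\gamma]=\sum_S(1-\rho)^{|S|}Y_S.$$
Hence, for disjoint sets $J_i$ of $k$ indices each,
$$\operatorname{Cov}\big(Y(\gamma),Y(\gamma^\rho)\big)\ge(1-\rho)^k\sum_i\operatorname{Var}\mathbb E[Y\mid\gamma_{J_i}].\tag{2.2}$$

We need the obstructions of [BB] in the following form.

**Lemma 2.1.** *Suppose that the walk is not Liouville, or that $\mu$ has finite second moment and $\Gamma_0$ maps onto $\mathbb Z$. Then $\kappa_n(\rho)\not\to0$ for each $\rho<1$.*

*Proof.* Let $f$ be bounded, harmonic and nonconstant. Then $\operatorname{Var}f(w_k)>0$ for some $k$. By (2.2), $\operatorname{Cov}(f(w_n),f(w_n^\rho))\ge(1-\rho)^k\operatorname{Var}f(w_k)$ for all $n\ge k$.

Now let $\varphi:\Gamma_0\to\mathbb Z$ be onto. The vector $(\varphi(w_{qn}),\varphi(w^\rho_{qn}))$ is a sum of $n$ i.i.d. square integrable vectors. Their coordinates are nonconstant and, by (2.2), have correlation at least $(1-\rho)^q$. By the central limit theorem, the signs of the two centred sums have a positive limiting covariance. ∎

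**In Sections 3–6 we assume that $\Gamma$ has no homomorphism onto $\mathbb Z$, and that $\mu$ is aperiodic with $H_1<\infty$.** Recall that a finite first moment implies $H_1<\infty$. Fix $r$ with $T\cup\{e\}\subset\operatorname{supp}\mu_r$.

## 3. The insertion inequality

For probability measures $\alpha,\beta$ on $\Gamma$, put
$$\nabla^R\alpha=\max_{t\in T}h(\alpha\delta_t,\alpha),\qquad\nabla^L\beta=\max_{t\in T}h(\delta_t\beta,\beta).$$
The triangle inequality gives $h(\alpha\delta_g,\alpha)\le|g|\nabla^R\alpha$ and $h(\delta_g\beta,\beta)\le|g|\nabla^L\beta$.

Let $\mathcal I$ be the space of finitely supported signed measures of total mass zero. We use the classical fact that
$$\mathcal I\ \text{ is spanned by the elements }\ D_{a,b}=(\delta_a-\delta_e)(\delta_b-\delta_e).\tag{3.1}$$
Indeed, if a linear functional $\Lambda$ on $\mathcal I$ kills every $D_{a,b}$, then $g\mapsto\Lambda(\delta_g-\delta_e)$ is a homomorphism $\Gamma\to\mathbb R$, and so vanishes.

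**Lemma 3.1.** *There is $C=C(\Gamma,T)$ such that for all probability measures $\alpha,\beta$ and all $g\in\Gamma$,*
$$h(\alpha\delta_g\beta,\alpha\beta)\le C|g|^2\,\nabla^R\alpha\,\nabla^L\beta .$$

*Proof.* Write $P_x=\alpha\delta_x\beta$. Given $a,b$, put $U_\pm=\alpha\delta_a\pm\alpha$ and $V_\pm=\delta_b\beta\pm\beta$. Define $\eta_{a,b}\ge0$ by
$$\eta_{a,b}(z)^2=\sum_y\frac{U_-(y)^2}{U_+(y)}\,\frac{V_-(y^{-1}z)^2}{V_+(y^{-1}z)},\qquad 0/0=0 .$$
Cauchy–Schwarz, applied to the convolution $U_-V_-$, gives the pointwise bound
$$|P_{ab}-P_a-P_b+P_e|\le\eta_{a,b}\,(P_{ab}+P_a+P_b+P_e)^{1/2}.\tag{3.2}$$
The sum $\sum_z\eta_{a,b}(z)^2$ factorizes, so (2.1) gives
$$\|\eta_{a,b}\|_2\le2|a||b|\,\nabla^R\alpha\,\nabla^L\beta.\tag{3.3}$$

If $t_1\cdots t_k$ is a geodesic word for $x$, with prefixes $x_i$, then
$$\delta_x-\delta_e=\sum_{i=1}^k(\delta_{t_i}-\delta_e)+\sum_{i=1}^kD_{x_{i-1},t_i}.\tag{3.4}$$
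By (3.1), we can fix a ball $B\supset T$ about $e$ such that each $\delta_t-\delta_e$, $t\in T$, is a linear combination of the $D_{a,b}$ indexed by
$$\mathcal P=\{(a,b):a,b,ab\in B\}.$$
By (3.4), the same then holds for $\delta_x-\delta_e$ for every $x\in B$.

Let $g=t_1\cdots t_k$ be geodesic, with $k\ge1$ and prefixes $g_i$. Let $M(z)$ and $m(z)$ be the maximum and minimum of $P_x(z)$ over $x\in B\cup\{g_1,\dots,g_k\}$. Expand each such $P_x-P_e$ as above. Every second difference that occurs involves only points of this set, so (3.2) gives
$$M-m\le C\sqrt M\,\Big(k\sum_{(a,b)\in\mathcal P}\eta_{a,b}+\sum_{i=1}^k\eta_{g_{i-1},t_i}\Big).$$
Where $M>0$, we have $|\sqrt{P_g}-\sqrt{P_e}|\le\sqrt M-\sqrt m\le(M-m)/\sqrt M$. Take $\ell^2$ norms and apply (3.3). ∎

## 4. Entropy increments

Fix $\theta\in(0,1]$. Given the original increments, the $\gamma_i^\theta$ are independent with laws
$$\omega_i=(1-\theta)\delta_{\gamma_i}+\theta\mu .$$
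So $w_j^\theta$ has conditional law $\sigma_j=\omega_1\cdots\omega_j$, and $\mathbb E\sigma_j=\mu_j$. Put
$$\Delta_j^\theta=\mathbb EH(\sigma_{j+1})-\mathbb EH(\sigma_j)=I(\gamma^\theta_{j+1};w^\theta_{j+1}\mid\gamma)\ge0.$$
In particular, $\Delta_j^1=H_{j+1}-H_j$.

By stationarity, $\Delta_j^\theta=I(\gamma_{j+2}^\theta;\gamma_2^\theta\cdots\gamma_{j+2}^\theta\mid\gamma)$. Multiplying on the left by the conditionally independent element $\gamma_1^\theta$ cannot increase this information. So $\Delta_j^\theta$ is nonincreasing in $j$. Concavity gives $\mathbb EH(\sigma_n)\le H_n$, and therefore
$$\sum_{j<n}\Delta_j^\theta\le H_n,\qquad\Delta_j^\theta\le\frac{H_{j+1}}{j+1}.\tag{4.1}$$

Bounding gradients by entropy increments is an idea from [EK] and [BDKY]. We need the following version.

**Lemma 4.1.** *With $C$ independent of $\theta$ and $j$,*
$$\mathbb E(\nabla^R\sigma_j)^2\le C\theta^{-1}\Delta_j^\theta,\qquad(\nabla^L\mu_j)^2\le C\Delta_j^1.$$

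*Proof.* For $u\in(\operatorname{supp}\mu)^r$, let $\bar u$ be its product and $\omega(u)=\prod_i\omega_{j+i}(u_i)$. Translation preserves entropy, so
$$H(\sigma_{j+r})-H(\sigma_j)=\sum_u\omega(u)\,{\rm KL}(\sigma_j\delta_{\bar u}\,\|\,\sigma_{j+r})\ge0.$$
Fix $u,v$ that differ in one coordinate. The event $(\gamma_{j+1},\dots,\gamma_{j+r})=u$ has positive probability and is independent of $\sigma_j$. On this event $\omega(u),\omega(v)\ge c\theta$. By (2.1) and the triangle inequality,
$$c\theta\,\mathbb E\,h^2(\sigma_j\delta_{\bar u},\sigma_j\delta_{\bar v})\le\mathbb EH(\sigma_{j+r})-\mathbb EH(\sigma_j)\le r\Delta_j^\theta .$$
For each $t\in T$, join a fixed tuple with product $e$ to a fixed tuple with product $t$, changing one coordinate at a time. This proves the first bound. The second is its mirror image with $\theta=1$. ∎

In particular, if $H_n=o(n)$, then for every $g$,
$$\|\mu_n(\delta_g-\delta_e)\|_1\to0,\qquad\|(\delta_g-\delta_e)\mu_n\|_1\to0.\tag{4.2}$$

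For fixed $n$ and $0\le j<n$, let
$$P_{j,g}=\sigma_j\delta_g\mu_{n-1-j},\qquad \bar P_j=\sigma_j\mu_{n-j}=\sum_s\mu(s)P_{j,s},\qquad\bar P_n=\sigma_n .$$
Thus $\bar P_j$ is the law of $w_n^\theta$ given $\gamma_1,\dots,\gamma_j$. On the event $\gamma_{j+1}=s$,
$$\bar P_{j+1}=(1-\theta)P_{j,s}+\theta\bar P_j\le\bar P_j/\mu(s),\qquad h(\bar P_{j+1},\bar P_j)\le h(P_{j,s},\bar P_j).\tag{4.3}$$
Define
$$A_n(g)=\sum_{j<n}\mathbb Eh^2(P_{j,g},P_{j,e}),\qquad B_n(s)=\sum_{j<n}\mathbb Eh^2(P_{j,s},\bar P_j).$$
Lemmas 3.1 and 4.1, and convexity of $h^2$, give
$$A_n(g)\le\sum_{j<n}\min\Big\{2,\frac C\theta|g|^4\Delta_j^\theta\Delta^1_{n-1-j}\Big\},\qquad B_n(s)\le2A_n(s)+2\sum_t\mu(t)A_n(t).\tag{4.4}$$

**Proof of Theorem C(1).** For each $j<n$, either $j+1\ge n/2$ or $n-j\ge n/2$. So (4.1) gives
$$\sum_{j<n}\Delta_j^\theta\Delta^1_{n-1-j}\le4H_n^2/n.$$
If $\alpha\le K\beta$, then ${\rm KL}(\alpha\|\beta)\le4Kh^2(\alpha,\beta)$ by (2.1). Since $\mu$ has finite support, the chain rule, (4.3) and (4.4) yield
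$$I(\gamma;w_n^\theta)=\sum_{j<n}\mathbb E\,{\rm KL}(\bar P_{j+1}\|\bar P_j)\le4\sum_{s\in\operatorname{supp}\mu}B_n(s)\le\frac{CH_n^2}{\theta n}.$$
Taking $\theta=\rho$ proves the information bound.

For total variation, take $\theta$ with $(1-\theta)^2=1-\rho$, so that $\theta\ge\rho/2$. Then $\pi_n^\rho=\mathbb E[\sigma_n\otimes\sigma_n]$. By Pinsker's inequality,
$$2d_n(\rho)=\big\|\mathbb E[(\sigma_n-\mu_n)\otimes(\sigma_n-\mu_n)]\big\|_1\le\mathbb E\|\sigma_n-\mu_n\|_1^2\le2I(\gamma;w_n^\theta).\qquad∎$$

When $H_n\asymp\sqrt n$, this bound does not tend to zero. The next two sections treat that case, and also infinitely supported measures.

## 5. Bounded functions of the endpoint

Keep $\theta$ fixed. For $u\in\ell^1(\Gamma)$, define
$$Q_n(u)^2=\sup_{|f|\le1}\sum_{j=0}^n\mathbb E\big|(\sigma_ju\mu_{n-j})(f)\big|^2,\qquad Q(u)=\sup_nQ_n(u).$$
Define $R(u)$ in the same way as $Q(u)$, with $\delta_{w_j}$ in place of $\sigma_j$. These are seminorms, possibly taking the value $\infty$. Jensen's inequality and (2.1) give
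$$Q(u)\le R(u),\qquad Q(\mu_Ku)\le Q(u),\qquad Q(\delta_g-\delta_e)^2\le4\sup_nA_n(g).\tag{5.1}$$
For the middle inequality, note that $\sigma_j\mu_K=\mathbb E[\sigma_{j+K}\mid\gamma_1,\dots,\gamma_j]$.

**Lemma 5.1.** *Every $u\in\mathcal I$ has $R(u)<\infty$. If $H_n=o(n)$, then also $R(\mu_Ku)\to0$ as $K\to\infty$.*

*Proof.* Given $x\ne y$, choose $k$ with $x,y\in\operatorname{supp}\mu_k$. For $|f|\le 1$, consider the martingale $M_i=\mathbb E[f(w_{n+k})\mid\gamma_1,\dots,\gamma_i]$. For $0\le j\le n$,
$$\mathbb E(M_{j+k}-M_j)^2\ge\mu_k(x)\mu_k(y)\,\mathbb E\big|(\delta_{w_j}(\delta_x-\delta_y)\mu_{n-j})(f)\big|^2 .$$
By orthogonality of martingale increments, the left sides sum to at most $k$. So $R(\delta_x-\delta_y)<\infty$, which proves the first claim.

For the second claim, by (3.1) we may take $u=(\delta_a-\delta_e)v$ with $v\in\mathcal I$. Let $\lambda=\mu_K(\delta_a-\delta_e)$. For any bounded function $G$,
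$$|\lambda(G)|^2\le\|\lambda\|_1\,(\mu_K\delta_a+\mu_K)(G^2).$$
Apply this to $G(x)=(\delta_{w_jx}v\mu_{n-j})(f)$, take expectations, and sum over $j$. Since $\mu_j\mu_K=\mu_{j+K}$, we get
$$R(\mu_Ku)^2\le\|\lambda\|_1\big(R(\delta_av)^2+R(v)^2\big).$$
This tends to zero by (4.2). ∎

**Proposition 5.2.** *Suppose that $H_n=o(n)$ and*
$$\sum_g\mu_k(g)\,Q(\delta_g-\delta_e)^2<\infty\quad\text{for every }k.\tag{5.2}$$
*Then $V_n:=\sup_{|f|\le1}\operatorname{Var}\sigma_n(f)\to0$.*

*Proof.* The martingale $\bar P_j(f)$ has increments $(1-\theta)(P_{j,\gamma_{j+1}}-\bar P_j)(f)$. A variance is at most the mean square distance to any constant. Applying this conditionally, with the constant $P_{j,e}(f)$, gives
$$V_n\le\sum_s\mu(s)\,Q_{n-1}(\delta_s-\delta_e)^2 .$$
By (5.2) and dominated convergence, it suffices to prove $Q_n(u)\to0$ for $u=\delta_s-\delta_e$ with $s\in\operatorname{supp}\mu$.

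Choose integers $0=k_0<k_1<\dots<k_L$, and put $K_i=k_{i+1}-k_i$. For $k_L\le j\le n$ and $|f|\le1$, set
$$Y=(\delta_{w_j}u\mu_{n-j})(f),\qquad Z=(\sigma_ju\mu_{n-j})(f)=\sum_S(1-\theta)^{|S|}Y_S .$$
Let $\mathbb E_i$ denote averaging over the increments with index in the window $(j-k_{i+1},\,j-k_i]$. A set $S$ either misses one of these $L$ windows or has at least $L$ elements. Therefore
$$\mathbb EZ^2\le(1-\theta)^{2L}\,\mathbb EY^2+\sum_{i<L}\mathbb E(\mathbb E_iZ)^2.$$
The operator $\mathbb E_i$ replaces the factors of $\sigma_j$ in its window by $\mu_{K_i}$. Jensen's inequality, applied to the last $k_i$ factors, gives
$$\mathbb E(\mathbb E_iZ)^2\le\sum_g\mu_{k_i}(g)\,\mathbb E\big|(\sigma_{j-k_{i+1}}\mu_{K_i}\delta_gu\mu_{n-j})(f)\big|^2 .$$
Each term of $Q_n(u)^2$ with $j<k_L$ is at most $\|u\mu_{n-j}\|_1^2$, which tends to zero by (4.2). Summing over $j$, we obtain
$$\limsup_nQ_n(u)^2\le(1-\theta)^{2L}R(u)^2+\sum_{i<L}\sum_g\mu_{k_i}(g)\,Q(\mu_{K_i}\delta_gu)^2.\tag{5.3}$$

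For fixed $g$, we have $Q(\mu_K\delta_gu)\to0$ as $K\to\infty$, by (5.1) and Lemma 5.1. Moreover,
$$Q(\mu_K\delta_gu)\le Q(\delta_{gs}-\delta_e)+Q(\delta_g-\delta_e).$$
The right side lies in $L^2(\mu_k)$ for every $k$, by (5.2) and the inequality $\mu_k(g)\mu(s)\le\mu_{k+1}(gs)$. So for fixed $k_i$, the $i$-th inner sum in (5.3) tends to zero as $K_i\to\infty$.

Choose $L$ large, and then choose $k_1,k_2,\dots,k_L$ successively. This makes the right side of (5.3) arbitrarily small. ∎

**Proof of Theorem C(2).** Necessity is Lemma 2.1. For sufficiency, (5.2) holds by (5.1) and Lemma 5.1, because $\mu$ has finite support. With $\theta=\rho$ and $|f|,|f'|\le1$,
$$\operatorname{Cov}(f(w_n),f'(w_n^\rho))=\operatorname{Cov}(f(w_n),\sigma_n(f'))\le\sqrt{V_n}\to0.\qquad∎$$

## 6. From bounded functions to total variation

**Proposition 6.1.** *Let $p\in\{2,4\}$. Suppose that $\mu$ has finite $p$-th moment and that*
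$$\Delta_j^\theta\le C_\theta(j+1)^{-2/p}\quad\text{for all }\theta\in(0,1],\ j\ge0.\tag{6.1}$$
*Let $\nu$ be a probability measure on $\Gamma\times\Gamma$ with both marginals $\mu$, such that $\nu\ge\varepsilon\,\mu\otimes\mu$ for some $\varepsilon\in(0,1)$. Then $\|\nu_n-\mu_n\otimes\mu_n\|_1\to0$.*

*Proof.* Fix $\theta$ with $(1-\theta)^2=1-\varepsilon$. Constants may now depend on $\theta$. From (4.4), (6.1) and $\min\{2,x\}\le2x^{p/4}$, we get
$$A_n(g)\le C|g|^p\sum_{j<n}\frac1{\sqrt{(j+1)(n-j)}}\le C|g|^p,\qquad B_n(s)\le C(1+|s|^p).\tag{6.2}$$
By (5.1), this implies (5.2). Also (6.1) implies $H_n=o(n)$. Hence $V_n\to0$.

*Step 1: uniform integrability.* Let $z$ have law $\mu_n$, independently of the increments, and write $\mathbf E$ for the joint expectation. Then $\ell_j=\bar P_j(z)/\mu_n(z)$, $0\le j\le n$, is a martingale with $\ell_0=1$. We claim that
$$\lim_{M\to\infty}\sup_n\mathbf E(\ell_n-M)_+=0.\tag{6.3}$$

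For $M>1$, let
$$\Phi(x)=\int_1^M(x-t)_+\frac{dt}t,\qquad b(y,x)=\Phi(y)-\Phi(x)-\Phi'(x)(y-x).$$
We have $0\le\Phi'\le\log M$ and $0\le\Phi''(x)\le1/x$ almost everywhere. Hence
$$b(y,x)\le|y-x|\log M,\qquad b(y,x)\le y\log\frac yx-y+x\le\frac{(y-x)^2}x .$$
If $y\le Kx$ with $K\ge1$, the second bound is at most $4K(\sqrt y-\sqrt x)^2$. If $y>4x$, the first bound is at most $3(\log M)(\sqrt y-\sqrt x)^2$. So, whenever $y\le Kx$,
$$b(y,x)\le\min\{4K,\ 16+3\log M\}\,(\sqrt y-\sqrt x)^2 .$$
By (4.3), this applies to $(y,x)=(\ell_{j+1},\ell_j)$ with $K=1/\mu(\gamma_{j+1})$. Using $\Phi(1)=0$ and the martingale property, we find
$$(\log M)\,\mathbf E(\ell_n-M)_+\le\mathbf E\Phi(\ell_n)=\sum_{j<n}\mathbf E\,b(\ell_{j+1},\ell_j)\le\sum_s\mu(s)\min\Big\{\frac4{\mu(s)},16+3\log M\Big\}B_n(s).$$
Divide by $\log M$. Then (6.2) and dominated convergence give (6.3).

*Step 2: decoupling.* Let $(\gamma_i,\gamma_i')$ be i.i.d. with law $(\nu-\varepsilon\mu\otimes\mu)/(1-\varepsilon)$. Both marginals of this law are $\mu$. Build $\omega_i,\sigma_n$ from the first sequence and $\omega_i',\sigma_n'$ from the second. By the choice of $\theta$, we have $\mathbb E[\omega_i\otimes\omega_i']=\nu$. Therefore
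$$\|\nu_n-\mu_n\otimes\mu_n\|_1=\big\|\mathbb E[\sigma_n\otimes(\sigma_n'-\mu_n)]\big\|_1=\sum_z\mu_n(z)\sup_{|f|\le1}\mathbb E\big[\ell_n(z)\,(\sigma_n'-\mu_n)(f)\big].$$
Write $\ell_n=\min\{\ell_n,M\}+(\ell_n-M)_+$. The last sum is then at most
$$M\sqrt{V_n}+2\,\mathbf E(\ell_n-M)_+ .$$
Let $n\to\infty$, and then $M\to\infty$. ∎

## 7. Entropy estimates

In this section, $\Gamma$ has no homomorphism onto $\mathbb Z$ and $\mu$ has finite second moment. Displacement bounds of the kind below are known for finitely supported measures; see [BTZ] and its references. We give proofs under our moment assumption.

We use an elementary bound. If $K$ is a random positive integer and $W\in E_K$, where the $E_k$ are fixed finite sets, then
$$H(W)\le H(K)+\mathbb E\log|E_K|\le\mathbb EK+\mathbb E\log|E_K|.\tag{7.1}$$

**The induced walk.** Let $N$ be a normal subgroup of finite index, and let $0=\tau_0<\tau_1<\cdots$ be the times at which the walk is in $N$. Then $X_k=w_{\tau_k}=\xi_1\cdots\xi_k$ has i.i.d. increments. Put $L_k=\sum_{\tau_{k-1}<i\le\tau_k}|\gamma_i|$.

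The time $\tau_1$ has an exponential tail, and $\gamma_i$ is independent of $\{\tau_1\ge i\}$. So Minkowski's inequality gives $\mathbb EL_1^2<\infty$, and hence
$$\mathbb E\max_{k\le n+1}L_k\le C\sqrt n.\tag{7.2}$$
Each $w_m$ with $m\le n$ has the form $X_ky$, with $k\le n$ and $|y|\le L_{k+1}$.

We claim that the induced walk is centred:
$$\mathbb E\varphi(\xi_1)=0\quad\text{for every homomorphism }\varphi:N\to\mathbb R.\tag{7.3}$$
As in [BT], this comes from the transfer. Take a transversal containing $e$, and extend $\varphi$ by $\varphi(vx)=\varphi(v)$ for $v\in N$ and $x$ in the transversal. Then $c(Ng,s)=\varphi(gs)-\varphi(g)$ is a well defined cocycle, and $|c(Ng,s)|\le C|s|$. The map $s\mapsto\sum_{x\in N\backslash\Gamma}c(x,s)$ is a homomorphism $\Gamma\to\mathbb R$, so it vanishes. The stationary measure on $N\backslash\Gamma$ is uniform, so each coset is visited once on average during $[0,\tau_1)$. Thus $\mathbb E\varphi(\xi_1)=\sum_s\mu(s)\sum_xc(x,s)=0$.

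**Lemma 7.1.** *If $\Gamma$ is virtually nilpotent, then $\mathbb E\max_{m\le n}|w_m|\le C\sqrt n$. If $\mu$ is also aperiodic, then (6.1) holds with $p=2$.*

*Proof.* For finite $\Gamma$, use (4.1). Otherwise take $N$ torsion-free nilpotent. On its Mal'cev completion, use exponential coordinates $x_i$ adapted to the lower central series, with weights $d_i$. Put $\|x\|=\max_i|x_i|^{1/d_i}$. We use three standard facts (see [G] for the first).

- On $N$ we have $1+\|x\|\asymp1+|x|$. Balls of radius $R\ge1$ in $\Gamma$ have size $\asymp R^d$ for some $d\ge1$.
- The coordinates of weight one are homomorphisms.
- By the Campbell–Hausdorff formula, $(xy)_i-x_i$ is a polynomial whose monomials have total weight at most $d_i$ and weight $b\ge1$ in $y$.

Fix $R\ge1$, and let $\tau$ be the first $k$ with $\|X_k\|>R$. Expand the $i$-th coordinate of $X_{\tau\wedge n}$ as the sum of its increments. By (7.3), the monomials with $b=1$ contribute a martingale of variance at most $CnR^{2d_i-2}$.

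Let $U=\sum_{k\le n}\|\xi_k\|^2$. The remaining monomials contribute at most $C\sum_{b=2}^{d_i}R^{d_i-b}U^{b/2}$ in absolute value. This is at most $R^{d_i}/2$ when $U\le\epsilon R^2$, for a small fixed $\epsilon>0$. The inequalities of Markov and Chebyshev now give $\mathbb P(\tau\le n)\le Cn/R^2$. Integrating over $R$ and using (7.2) proves the first claim.

Applying (7.1) with $K=1+\lfloor|w_n|/\sqrt n\rfloor$ gives
$$H_n\le\tfrac d2\log n+C.$$

For a matching lower bound, we use the Nash inequality for groups with growth of degree $d$ [W, §14]. It says that every probability measure $\alpha$ satisfies
$$\|\alpha\|_2^{2+4/d}\le C\sum_{t\in T}\|\alpha\delta_t-\alpha\|_2^2 .$$
Any product $\lambda$ of $r$ consecutive $\omega_i$ dominates $\theta^r\mu_r$. Hence
$$\|\alpha\|_2^2-\|\alpha\lambda\|_2^2=\tfrac12\sum_{x,y}\lambda(x)\lambda(y)\|\alpha\delta_x-\alpha\delta_y\|_2^2\ge c_\theta\|\alpha\|_2^{2+4/d}.$$
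Iteration gives $\|\sigma_n\|_2^2\le C_\theta n^{-d/2}$, so
$$H(\sigma_n)\ge-\log\|\sigma_n\|_2^2\ge\tfrac d2\log n-C_\theta.$$
Since $\Delta_j^\theta$ is nonincreasing, $n\Delta^\theta_{2n-1}\le H_{2n}-\mathbb EH(\sigma_n)\le C_\theta$. This gives (6.1). ∎

**Lemma 7.2.** *We have $H_n=O(\sqrt n)$ if $\Gamma$ is a virtually solvable subgroup of $GL_D(\Bbbk)$ for a global field $\Bbbk$, or if $\Gamma=L\wr D_\infty$ with $L$ finite.*

*Proof.* In the linear case, pass to a finite extension of $\Bbbk$ and conjugate. By the Lie–Kolchin theorem, we may then take $N$ upper triangular. All entries of elements of $\Gamma$ lie in a ring of $S$-integers $\mathcal O_S$, where $S$ is a finite nonempty set of places containing the archimedean ones. Normalize each $|\cdot|_v$ to satisfy the triangle inequality, and put
$$\lambda(g)=\log\max\{1,|g_{ij}|_v: i,j\le D,\ v\in S\}.$$
Then $\lambda(gg')\le\lambda(g)+\lambda(g')+\log D$ and $\lambda(g)\le C|g|$. Since $\mathcal O_S$ is discrete in $\prod_{v\in S}\Bbbk_v$, at most $e^{C(t+1)}$ elements of $\Gamma$ satisfy $\lambda(g)\le t$.

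An entry of $\xi_1\cdots\xi_k$ is a sum of at most $(k+1)^D$ products. Each product consists of fewer than $D$ off-diagonal entries and at most $D$ runs of diagonal entries. Each run equals $(X_b)_{ii}/(X_a)_{ii}$ for some $i$ and some $a\le b\le k$. Therefore
$$\max_{k\le n}\lambda(X_k)\le D\log(n+1)+D\max_{k\le n}\lambda(\xi_k)+2D\max_{i,\,v,\,k\le n}\big|\log|(X_k)_{ii}|_v\big| .$$
By (7.3), each $\log|(X_k)_{ii}|_v$ is a centred random walk on $\mathbb R$ with finite variance. Doob's inequality and (7.2) give $\mathbb E\lambda(w_n)\le C\sqrt n$. Now apply (7.1).

In $L\wr D_\infty$, let $\bar w_m$ be the projection of $w_m$ to $D_\infty$. The cursor and all nontrivial lamps of $w_n$ lie within distance
$$R=\max_{m\le n}|\bar w_m|+C\max_{m\le n}|\gamma_m|$$
of the identity of $D_\infty$. At most $e^{C(R+1)}$ elements have this property. By Lemma 7.1 and the second moment assumption, $\mathbb ER\le C\sqrt n$. Apply (7.1) again. ∎

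## 8. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Necessity is Lemma 2.1.

Suppose that $\Gamma_0$ has no homomorphism onto $\mathbb Z$. The aperiodic pair $(\Gamma_0,\mu_q)$ inherits hypothesis (a) or (b). In case (a), it satisfies (6.1) with $p=2$, by Lemma 7.1. In case (b), it satisfies (6.1) with $p=4$, by (4.1).

Let $\rho\in(0,1)$. The measure $\nu=\pi_q^\rho$ has marginals $\mu_q$ and dominates $\rho^q\mu_q\otimes\mu_q$. Proposition 6.1 gives $d_{qn}(\rho)\to0$.

For $0<i<q$,
$$d_{qn+i}(\rho)\le d_{qn}(\rho)+\big\|(\mu_{qn}\otimes\mu_{qn})(\pi_i^\rho-\mu_i\otimes\mu_i)\big\|_1 .$$
If $x,y\in\operatorname{supp}\mu_i$, then $xy^{-1}\in\Gamma_0$. So $\|\mu_{qn}(\delta_x-\delta_y)\|_1\to0$, by (4.2) applied on $\Gamma_0$. The last term therefore tends to zero by dominated convergence. ∎

**Proof of Corollary B.** (1) If $\Gamma$ is not virtually solvable, it is nonamenable by the Tits alternative. The walk is then not Liouville [KV]. So Lemma 2.1 shows that both conditions are necessary. Conversely, if $\Gamma_0$ has no homomorphism onto $\mathbb Z$, then neither does $\Gamma$. Lemma 7.2 and Theorem A(b) then apply.

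(2) The group is generated by torsion elements, so it has no homomorphism onto $\mathbb Z$. Apply Lemma 7.2 and Theorem A(b).

(3) By [AAMV, Theorem 2], every symmetric finitely supported measure on a principal group $M(A,B)$ of directed automorphisms of the $m$-ary tree satisfies $H_n\le Cn^\alpha$, where $\alpha=\log m/\log\frac{m^2}{m-1}$. The first Grigorchuk group is of this form, with $m=2$, directed part $\{e,b,c,d\}$ and rooted part $\{e,a\}$. So $H_n=O(\sqrt n)$. It is a torsion group, so $\Gamma_0$ has no homomorphism onto $\mathbb Z$. Apply Theorem A(b). ∎

## 9. A Liouville walk that is not noise sensitive

A group is *large* if some finite index subgroup maps onto a nonabelian free group.

**Proposition 9.1.** *For a symmetric finitely supported walk on a large group $G$, and any $\rho_0<1$, we have $\inf_{\rho\le\rho_0}d_m(\rho)\to1$ as $m\to\infty$.*

Following an idea of [BeT], we read an additive statistic along a geodesic. We use a quasimorphism in place of their homomorphism.

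*Proof.* Choose a normal subgroup $N$ of finite index and a surjection $p:N\to F$ onto a nonabelian free group. Let $X\ni e$ be a transversal, and write $x\cdot g$ for the representative of $Nxg$. Then
$$c(x,g)=p\big(xg(x\cdot g)^{-1}\big)$$
satisfies $c(x,gg')=c(x,g)\,c(x\cdot g,g')$.

For a reduced word $u$, let $\varphi(y)$ be the number of occurrences of $u$ in the reduced word $y\in F$, minus the number of occurrences of $u^{-1}$. This is a Brooks quasimorphism [Br]: $\varphi(y^{-1})=-\varphi(y)$, and $\varphi(yy')-\varphi(y)-\varphi(y')$ is bounded. Put
$$\psi(g)=\sum_{x\in X}\varphi(c(x,g)).$$
Then $\psi(g^{-1})=-\psi(g)$, and $|\psi(gg')-\psi(g)-\psi(g')|\le D$ for some $D$. By symmetry of $\mu$, we have $\mathbb E\psi(w_n)=0$.

*Step 1: $u$ can be chosen so that $\psi$ is unbounded.* Let $s,t$ be distinct basis elements of $F$, with lifts $a,b\in N$. For a large integer $l$, put
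$$g=a^lba^{l^2}ba^{l^3}b,\qquad u=ts^lts^{l^2}t .$$
The restriction $p_x$ of $c(x,\cdot)$ to $N$ is a homomorphism. Consider the bi-infinite periodic word obtained from the cyclic reduction of $p_x(g)$. Call a maximal finite subword that is a power of $s$ a *run*. After conjugating, assume that $A=p_x(a)$ is cyclically reduced, and put $B=p_x(b)$.

If $A$ and $B$ commute, then $p_x(g)$ is a power of an element independent of $l$. All runs then have length $O(1)$.

If they do not commute, cancellation in $A^iBA^j$ is bounded uniformly in $i,j>0$. So all runs again have length $O(1)$, unless $A$ is a power of $s$. In that case there are three long runs per period. Their lengths are $|A|l+O(1)$, $|A|l^2+O(1)$ and $|A|l^3+O(1)$, in this cyclic order.

Thus, for large $l$, a run of length $l^2$ is never followed by a run of length $l$. So $u^{-1}$ occurs in none of these periodic words. Fix such an $l$. Then $\varphi(p_x(g^k))$ is bounded below for each $x$, while $\varphi(p(g^k))\ge k-1$. Hence $\psi(g^k)\to\infty$.

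*Step 2: positive correlation.* Choose $g_0$ with $|\psi(g_0)|\ge2D+1$, and $k$ with $\mu_k(g_0)>0$. Condition on a block of $k$ consecutive increments, with product $g'$. The conditional mean of $\psi(w_n)$ is within $2D$ of $\psi(g')$. Its variance is therefore at least $\mu_k(g_0)$. Applying (2.2) to $\lfloor n/k\rfloor$ disjoint blocks gives $c_0>0$ such that
$$\mathbb E\,\psi(w_n)\psi(w_n^\rho)\ge c_0n\qquad(n\ge k,\ \rho\le\rho_0).\tag{9.1}$$

*Step 3: fluctuations.* Let $a_m(x)=\mathbb E\varphi(c(x,w_m))$. Given $x,x'\in X$, let $\tau$ be the first time that $x\cdot w_\tau=x'$. The number $\varphi(c(x,w_{\tau+m}))$ is within $C(\tau+1)$ of both $\varphi(c(x,w_m))$ and $\varphi(c(x',w_\tau^{-1}w_{\tau+m}))$. So $|a_m(x)-a_m(x')|\le C$. Since $\sum_xa_m(x)=0$, we get $|a_m(x)|\le C$.

Fix $x$, and put $y_j=c(x,w_j)$. This is a path in $F$ with bounded steps. For $j\le m$,
$$\mathbb E[\varphi(y_m)\mid\gamma_1,\dots,\gamma_j]=\varphi(y_j)+a_{m-j}(x\cdot w_j)+O(1)=\varphi(y_j)+O(1).$$
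So $\varphi(y_j)$ stays within a bounded distance of a martingale with bounded increments. The inequalities of Azuma and Doob give, for all $j_0\ge0$ and $n,k\ge1$,
$$\mathbb E\psi(w_n)^4\le Cn^2,\qquad\mathbb E\max_{|j-j_0|\le k}|\varphi(y_j)-\varphi(y_{j_0})|^2\le Ck.\tag{9.2}$$

*Step 4: reading intermediate values from the endpoint.* With $x$ uniform, the chain $(x\cdot w_j,\gamma_{j+1})$ is stationary and ergodic. By Kingman's theorem, $|y_j|/j$ converges almost surely to a constant $\lambda$, for each $x$.

We have $\lambda>0$. Indeed, $(y_j,x\cdot w_j)$ is the symmetric walk on the Schreier graph of $\ker p\backslash G$. This graph is quasi-isometric to $F$, hence nonamenable. So $\sup_y\mathbb P(y_j=y)$ decays exponentially, whereas the ball of radius $\epsilon j$ in $F$ has only $e^{O(\epsilon j)}$ elements.

Fix $M$ and put $n=\lfloor m/(M+1)\rfloor$. For $0\le i\le M$, let $z_i$ be the prefix of length $\lfloor\lambda in\rfloor$ of the reduced word $y_m$. These prefixes exist with probability tending to one. The Cayley graph of $F$ is a tree, so the path passes within a bounded distance of $z_i$ at some time $j_i\le m$. Since $|y_j|/j\to\lambda$, we have $j_i=in+o(n)$. By (9.2),
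$$\varphi(z_i)-\varphi(y_{in})=o(\sqrt n)\quad\text{in probability}.$$

Let $W_i=w_{(i-1)n}^{-1}w_{in}$. Sum the last estimate over $x$ and take differences in $i$. This shows that, for $1\le i\le M$, the value $\psi(W_i)$ equals a deterministic function of $w_m$, up to an error $o(\sqrt n)$ in probability.

*Step 5: the test.* Define $W_i^\rho$ in the same way from the resampled walk, and put
$$Z=\frac1{Mn}\sum_{i=1}^M\psi(W_i)\psi(W_i^\rho).$$
By Step 4 and (9.2), $Z$ is within $o(1)$ in probability of a function $\hat Z(w_m,w_m^\rho)$, where $\hat Z$ does not depend on $\rho$. The error is uniform in $\rho\in[0,1]$, because these estimates involve only the two marginal walks.

The summands of $Z$ are independent, so $\operatorname{Var}Z\le C/M$ by (9.2). By (9.1), $\mathbb EZ\ge c_0$ for $\rho\le\rho_0$ and large $m$. For $\rho=1$ we have $\mathbb EZ=0$. The event $\{\hat Z>c_0/2\}$ and Chebyshev's inequality give
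$$\liminf_m\inf_{\rho\le\rho_0}d_m(\rho)\ge1-\frac{C}{c_0^2M}.$$
Let $M\to\infty$. ∎

**Proof of Theorem D.** We take a diagonal product of a sparse sequence of finite groups, a device used for instance in [KP] and [BZ].

Let $\mathfrak G=\langle a,b,c,d\rangle$ be the first Grigorchuk group. All walks below are driven by the uniform measure on these four generators. For $k\ge3$, let $G_k$ be the group presented by all relations of $\mathfrak G$ of length at most $k$. Every finitely presented group that maps onto $\mathfrak G$ is large [GH, BGH], so $G_k$ is large. Let $\bar G_k$ be its maximal residually finite quotient. This quotient is still large, because free groups are residually finite.

We construct finite groups $F_i$ inductively.

1. Choose $m_i>m_{i-1}$, where $m_0=1$, such that $m_i\ge i\sum_{j<i}\log|F_j|$.
2. By Proposition 9.1, choose $n_i\ge m_i$ such that on $\bar G_{2m_i}$ we have $d_{n_i}(\rho)\ge1-1/i$ for all $\rho\le1-1/i$.
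3. Choose a finite quotient map $\bar G_{2m_i}\to F_i$ that is injective on the ball of radius $n_i$.

Let $\Gamma\le\mathfrak G\times\prod_iF_i$ be generated by the diagonal images of $a,b,c,d$. These are distinct involutions with $bcd=e$. So our walk on $\Gamma$ is an aperiodic simple random walk.

*The group $\Gamma$ is torsion.* Every word has a power that is trivial in $\mathfrak G$. That power is trivial in all but finitely many $F_i$, so it has finite order in $\Gamma$.

*The walk is Liouville.* Two words of length $m_i$ that agree in $\mathfrak G$ also agree in every $F_j$ with $j\ge i$. Hence
$$H_{m_i}(\Gamma)\le H_{m_i}(\mathfrak G)+\sum_{j<i}\log|F_j|\le C\sqrt{m_i}+m_i/i .$$
The ratio $H_n/n$ converges by subadditivity, so its limit is zero.

*The walk is not noise sensitive.* The value of $d_{n_i}(\rho)$ is the same on $F_i$ as on $\bar G_{2m_i}$, and projection from $\Gamma$ to $F_i$ cannot increase total variation. So on $\Gamma$ we have $d_{n_i}(\rho)\to1$ for every $\rho<1$. ∎
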